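\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem*{rem}{Remark}
\newtheorem*{defn}{Definition}

\begin{document}

\title[Skinning maps for large genus]{The growth of the diameter and the contraction of skinning maps for large genus}
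\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine how the two basic constants of Thurston's skinning map depend on the genus. Among acylindrical hyperbolic $3$-manifolds whose boundary components have genus at most $g$, the largest diameter of a skinning image grows like $\ln(g)$, and the largest norm of the derivative lies between $1-10/g$ and $1-g^{-C}$. The constant $C$ is absolute, and neither the injectivity radius nor the number of boundary components enters. As an application, Thurston's gluing iteration converges in a number of steps polynomial in $g$.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a compact oriented $3$-manifold, and let $\partial_0M$ be the union of its boundary components other than tori. We call $M$ \emph{acylindrical} if $\partial_0M\neq\emptyset$ and, once the tori are removed, $M$ carries a complete hyperbolic metric of finite volume with totally geodesic boundary. Let $X_M$ be this boundary surface and $g(M)$ the largest genus of its components. The Teichm\"uller space $\sT(\partial_0M)$ is the product of the Teichm\"uller spaces of the components, and we give it the maximum $d_T$ of their Teichm\"uller metrics.

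Every $X\in\sT(\partial_0M)$ is the conformal boundary of a quasiconformal deformation of this hyperbolic structure. The cover corresponding to a component of $\partial_0M$ is quasi-Fuchsian, so it has a second conformal boundary component. These new surfaces define the \emph{skinning map}
\[\sigma_M:\sT(\partial_0M)\to\sT(\overline{\partial_0M}).\]
It is holomorphic, and $\sigma_M(X_M)$ is the mirror image $\overline{X_M}$.

Thurston's Bounded Image Theorem says that the image of $\sigma_M$ has finite diameter $\diam(\sigma_M)$ (see \cite{Ken10} for a proof). McMullen \cite{McM90} proved that $\sup\|d\sigma_M\|<1$. Either result produces the fixed point needed to glue hyperbolic structures, but neither proof gives a value for its constant. The problem of making the first result quantitative is raised in \cite{BKM21,LZ24}. Bridgeman, Brock and Bromberg \cite{BBB23} point to the second as the one step in their work on renormalized volume where the dependence on the genus is not controlled. Set
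\[\mathcal D(g)=\sup_{g(M)\leq g}\diam(\sigma_M),\qquad \mathcal C(g)=\sup_{g(M)\leq g}\ \sup_X\|d\sigma_M(X)\|.\]
We find the order of growth of both quantities. Our first result is an effective Bounded Image Theorem.

\begin{theorem}\label{mt}
There is an absolute constant $C$ such that for every acylindrical $M$ with $g(M)\leq g$ and every $X\in\sT(\partial_0M)$,
\[d_T\big(\sigma_M(X),\overline{X_M}\big)\leq C\ln(g).\]
\end{theorem}

\begin{rem}
Kent \cite{Ken10} bounded $\diam(\sigma_M)$ in terms of the volume of $M$, and gave examples with arbitrarily large diameter. Kent and Minsky \cite{KM14} treated boundaries with a deep collar, and Bromberg, Kent and Minsky \cite{BKM21} bounded $\sigma_M$ along thick Teichm\"uller geodesics. In the last two results the constants depend on a lower bound for the injectivity radius. Minsky conjectured that some bound depending only on the topology of $\partial M$ exists \cite[Conjecture 1.1]{LZ24}, and Luo and Zhang \cite{LZ24} proved this for reflection groups. Theorem \ref{mt} implies that qualitative statement. It also supplies the rate, which turns out to be optimal, and removes the number of boundary components from the bound.
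\end{rem}

The second result makes McMullen's theorem effective, with a polynomial gap.

\begin{theorem}\label{mt-2}
There is an absolute constant $C$ such that for every acylindrical $M$ with $g(M)\leq g$,
\[\|d\sigma_M(X)\|\leq 1-g^{-C}\qquad\text{for all }X\in\sT(\partial_0M).\]
\end{theorem}

\begin{rem}
It was observed in \cite{BKM21} that McMullen's constant depends only on the topology of $\partial M$, but the argument gives no rate. Cremaschi and Dello Schiavo \cite{CDS21}, following Barrett and Diller \cite{BD96}, found an explicit constant which depends also on the systole of $X$.
\end{rem}

Both theorems are sharp up to the value of $C$.

\begin{theorem}\label{mt-3}
For every $g\geq2$ there is an acylindrical $M$ with connected boundary of genus $g$ such that
\[\|d\sigma_M(X_M)\|\geq1-\frac{10}{g}\qquad\text{and}\qquad\diam(\sigma_M)\geq\frac12\ln(g)-2.\]
Hence, as $g\to\infty$, both $\mathcal D(g)$ and $-\ln(1-\mathcal C(g))$ are uniformly comparable to $\ln(g)$.
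\end{theorem}

Now let $M$ be a finite disjoint union of acylindrical manifolds, and let $\tau$ be an orientation-reversing involution which pairs off the components of $\partial_0M$. The hyperbolic structure on $M/\tau$ corresponds to the fixed point $X_\tau$ of $\tau\circ\sigma_M$.

\begin{corollary}
There is an absolute constant $C$ such that if $g(M)\leq g$, then $d_T(X_\tau,\tau(\overline{X_M}))\leq C\ln(g)$. Moreover, for every $X$ and $0<\eps<1$,
\[d_T\big((\tau\circ\sigma_M)^k(X),X_\tau\big)\leq\eps\qquad\text{whenever }k\geq g^{C}\ln(2/\eps).\]
\end{corollary}

\begin{proof}
The map $\tau$ is an isometry. By Theorem \ref{mt}, the image of $\tau\circ\sigma_M$ lies in the ball of radius $C\ln(g)$ about $\tau(\overline{X_M})$. By Theorem \ref{mt-2}, the distance to $X_\tau$ after $k$ steps is then at most $2C\ln(g)(1-g^{-C})^{k-1}$. Enlarging $C$ gives the claim.
\end{proof}

\begin{question}
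Does $\mathcal D(g)/\ln(g)$ converge? Is $1-\mathcal C(g)$ uniformly comparable to $1/g$?
\end{question}

The final summation in the proof of Theorem \ref{mt} is modelled on an argument of Wu \cite{Wu20}. To bound the Weil-Petersson variation of the length of a loop, he applies a mean value inequality on small discs centered along the loop, controls the overlap of these discs, and sums by the Cauchy-Schwarz inequality. Only local geometry enters, so the constants do not degenerate. We sum in a similar way, for a deformation of finite and arbitrary size. The $L^2$-norm on a disc becomes a sum of squares over the components of the domain of discontinuity which meet the disc. Lemma \ref{overlap} plays the role of the overlap inequality \cite[Proposition 4.1]{Wu20}.

Most of the work goes into Proposition \ref{osc}, which replaces the mean value inequality. It is an estimate of the kind familiar from Schramm's transboundary extremal length \cite{Sch95}, a discrete relative of which is used in \cite{LZ24}. Such estimates hold when the components are uniformly fat \cite{Bon11}, and they can fail for parallel slits \cite{HL19}. Esmayli and Rajala \cite{ER24} treat components which contain tripods and satisfy a packing condition. Our components are not uniformly fat, and they may be arbitrarily close to slits. We show that a slit can occur only if the group rotates the nearby components through all directions.

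No compactness argument is used, so $C$ could be computed, although we have not done so. We do not treat rank one cusps or torsion, which are allowed in \cite{LZ24}.

\medskip
\noindent\textbf{Plan of the paper.} Section \ref{sec-prel} fixes notation and states the results we quote. Section \ref{sec-two} contains two bounds on the components of the domain of discontinuity. They lead to a packing inequality in Section \ref{sec-pack} and to the oscillation inequality in Section \ref{sec-osc}. Theorem \ref{mt} is proved in Section \ref{sec-mt}, and the other two theorems in Section \ref{sec-last}.

\section{Preliminaries}\label{sec-prel}
Throughout, $g\geq g(M)\geq 2$. The letters $C,c$ denote positive absolute constants which may change from line to line, and $g^{O(1)}$ denotes a quantity at most $g^C$. An integer $n\geq10$ appears in Sections \ref{sec-two}--\ref{sec-osc}. Constants may depend on it until it receives an absolute value in Section \ref{sec-osc}. We write $|E|$ for the Lebesgue measure of a subset of $\R$ or $\C$, and $B(z,r)$ for an open Euclidean disc.

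\subsection{The domain of discontinuity}
Let $\Gamma^\circ$ be the Kleinian group of the structure with geodesic boundary. The closures of the components of its domain of discontinuity are pairwise disjoint round discs. Fix a component $\Sigma$ of $\partial_0M$ and a disc $D_0$ lying over it, and normalize so that $\infty$ is interior to $D_0$. Denote the other discs by $D_j$, $j\in J$.

Fix $X\in\sT(\partial_0M)$. Its group is $\Gamma=\phi\Gamma^\circ\phi^{-1}$, where $\phi$ is quasiconformal and fixes $\infty$. Put $K_j=\phi(D_j)$. The stabilizer $\Gamma_j$ of $K_j$ is a quasi-Fuchsian closed surface group of genus at most $g$, with limit set $\partial K_j$. Set
\[W=\hat\C\setminus K_0,\qquad W^\circ=\hat\C\setminus D_0,\qquad Y=W/\Gamma_0,\qquad Y^\circ=W^\circ/\Gamma_0^\circ.\]
Then $Y$ and $Y^\circ$ are the $\Sigma$-components of $\sigma_M(X)$ and $\overline{X_M}$. The map $f=\phi^{-1}:W\to W^\circ$ descends to a homeomorphism which respects the markings.

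For $j\in J$ let $d_j$ be the Euclidean diameter of $K_j$, and choose a point $z_j\in K_j$. We use three facts.
\begin{enumerate}
\item The $K_j$ are pairwise disjoint closed Jordan domains. A nontrivial element of $\Gamma_j$ is loxodromic with both fixed points in $K_j$. In particular $\Gamma_0$ acts freely on $J$.
\item The limit set has zero area, by Ahlfors' theorem \cite{Ahl66}.
\item Since $\phi$ is quasisymmetric on $\C$, there is $\kappa>0$ with
\begin{equation}\label{fat}
|K_j|\geq\kappa d_j^2\qquad(j\in J).
\end{equation}
\end{enumerate}
The number $\kappa$ depends on $M$ and $X$. It is used only to see that certain sums and suprema are finite. We are free to conjugate $\Gamma$ by a Euclidean similarity.

\subsection{Orbits of quasi-Fuchsian groups}
Let $o=(0,1)$ in the upper half-space $\mathbb H^3$. For a M\"obius map $\gamma$, let $\|\gamma\|$ be the operator norm of a lift to $SL_2(\C)$. Then $\|\gamma\|^2=e^{d(o,\gamma o)}$, and $\gamma^{\pm1}$ are $\|\gamma\|^2$-Lipschitz for the chordal metric. We say that $\gamma$ is \emph{$\eps$-close to the identity} if some lift satisfies $\|\gamma-I\|\leq\eps$.

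The following is the usual consequence of sweeping out the convex core by simplicial hyperbolic surfaces.

\begin{theorem}[Thurston \cite{Thu}, Canary \cite{Can96}; see also \cite{Fan99}]\label{filling}
Let $x$ be a point in the convex core of a quasi-Fuchsian manifold homotopy equivalent to a closed surface. Then there is a $1$-Lipschitz homotopy equivalence from a closed hyperbolic surface to the manifold whose image passes within distance $1$ of $x$.
\end{theorem}

\begin{lemma}\label{orbit}
Suppose that $\partial K_j$ contains two points of $\{|z|\leq2\}$ at distance at least $\frac12$. Then for every $T>0$ the group $\Gamma_j$ has at least $\frac{\cosh T-1}{2g-2}$ elements with $\|\gamma\|\leq Ce^T$.
\end{lemma}

\begin{proof}
The geodesic joining the two points passes within distance $C$ of $o$. By Theorem \ref{filling} there is an equivariant $1$-Lipschitz map $\mathbb H^2\to\mathbb H^3$ which sends some point $p$ within distance $C$ of $o$. The disc of radius $T$ about $p$ has area $2\pi(\cosh T-1)$, and the quotient surface has area at most $4\pi(g-1)$. So the disc contains points $\gamma_1y,\dots,\gamma_my$ of one orbit, with $m\geq\frac{\cosh T-1}{2g-2}$. Each $\gamma_1\gamma_i^{-1}$ moves $p$ by at most $2T$, and hence moves $o$ by at most $2T+C$.
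\end{proof}

\subsection{The Teichm\"uller metric}
Kerckhoff's formula \cite{Ker80} states that
\begin{equation}\label{kerck}
d_T(Y,Y^\circ)=\frac12\ln\sup_\alpha\frac{\Ext_{Y^\circ}(\alpha)}{\Ext_Y(\alpha)},
\end{equation}
where $\alpha$ runs over essential simple closed curves and $\Ext$ is extremal length. The norm of the tangent vector given by a Beltrami differential $\mu$ is $\sup|\int\mu q|$, taken over holomorphic quadratic differentials with $\|q\|=\int|q|\leq1$. We also need the following result.

\begin{theorem}[Krushkal \cite{Kru92}; see also \cite{Miy19}]\label{green}
On the Teichm\"uller space of a closed surface of genus at least two, the function $\ln\tanh d_T(Y,\cdot)$ is plurisubharmonic for every $Y$.
\end{theorem}

\section{Two bounds on the components}\label{sec-two}
The first bound limits the number of components visible at one place and one scale.

\begin{proposition}\label{count}
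There is $N=g^{O(1)}$ such that every Euclidean disc of radius $r$ meets at most $N$ of the sets $K_j$, $j\in J$, with $d_j\geq r$.
\end{proposition}

\begin{proof}
We may assume that the disc is the unit disc $\D$. If some $K_j$ contains $\D$, then no other one meets $\D$. Otherwise, for each $j$ in question, the connected set $\partial K_j$ meets $\D$ and has diameter at least $1$. Lemma \ref{orbit} with $\cosh T=2g$ gives a nontrivial $\gamma_j\in\Gamma_j$ with $\|\gamma_j\|\leq H:=Cg$.

Choose lifts, and suppose that $\|\gamma_i-\gamma_j\|\leq H^{-3}/100$ for some $i\neq j$. Then both $\beta=\gamma_i^{-1}\gamma_j$ and $\gamma_i\beta^{-1}\gamma_i^{-1}$ are $\frac1{100}$-close to the identity. Hence
\[|\tr^2\beta-4|+|\tr[\beta,\gamma_i]-2|<1.\]
By J\o rgensen's inequality \cite{Jor76}, the discrete group $\langle\beta,\gamma_i\rangle=\langle\gamma_i,\gamma_j\rangle$ is elementary. This is impossible, since $\gamma_i$ and $\gamma_j$ are loxodromic with disjoint fixed point sets. So the matrices $\gamma_j$ are $H^{-3}/100$-separated in a ball of radius $H$ in $\C^4$, and there are at most $(CH^4)^8$ of them.
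\end{proof}

\begin{corollary}\label{edge}
Let $E\subset\C$ be a union of at most two curves, of total length at most $L$. For $t\geq1$,
\[\sum\big\{d_j^2:\ d_j\leq L,\ \dist(K_j,E)\leq td_j\big\}\leq Ct^2NL^2.\]
\end{corollary}

\begin{proof}
Let $r=2^{-k}L$ with $k\geq1$. The sets in the sum with $r<d_j\leq2r$ meet the closed $2tr$-neighbourhood of $E$, which is covered by $Ct^22^k$ discs of radius $r$. They contribute at most $Ct^2N2^{-k}L^2$. Now sum over $k$.
\end{proof}

The second bound concerns the shape of a component. Fix $n\geq10$, and call a pair of distinct points $p,p'$ \emph{flat} if $|\im(p-p')|\leq\frac1n|\re(p-p')|$.

\begin{proposition}\label{dich}
There are $A\geq10$, depending only on $n$, and $\delta\in(0,\frac12]$ with $\delta^{-1}=g^{O(1)}$, such that each $j\in J$ satisfies one of the following. Here $B_j=B(z_j,Ad_j)$.
\begin{enumerate}
\item The set $K_j$ contains a flat pair with $|p-p'|\geq\delta d_j$.
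\item There is a disc $V$ of radius $d_j$ with the following property. For every $\theta\in\R$ there are $\gamma\in\Gamma_j$ and $s\in\R$ with $\frac12\leq|s|\leq1$ such that $\overline{\gamma(V)}\subset B_j$ and
\[|\gamma'(z)-se^{i\theta}|\leq\frac{|s|}{10n}\qquad\text{for all }z\in V.\]
\end{enumerate}
\end{proposition}

Normalize so that $z_j=0$ and $d_j=1$, and write $K=K_j\subset\overline\D$. The proposition is the combination of the next two lemmas.

\begin{lemma}
There are $\eps>0$ and $A\geq10$, depending only on $n$, such that (2) holds if some nontrivial $\beta\in\Gamma_j$ is $\eps$-close to the identity.
\end{lemma}

\begin{proof}
Let $Z$ be a large constant and put $\eps=Z^{-2}/2$. Write
\[\beta=\exp\xi,\qquad\xi=\begin{pmatrix}\xi_1&\xi_2\\ \xi_3&-\xi_1\end{pmatrix},\qquad\|\xi\|\leq Z^{-2}.\]
The fixed points of $\beta$ lie in $\overline\D$ and are the roots of $\xi_3z^2-2\xi_1z-\xi_2$. So $\xi_3\neq0$ and $|\xi_1|,|\xi_2|\leq|\xi_3|$. In particular $\|\xi\|\leq2|\xi_3|$.

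Let $V$ be the disc of radius $1$ about $iZ\overline{\xi_3}/|\xi_3|$. Given $t\in[-1,1]$, choose an integer $k$ with $\big|k|\xi_3|Z-t\big|\leq1/Z$. Then $\|k\xi\|\leq4/Z$, and so $\beta^k=I+k\xi+O(Z^{-2})$. For $z\in V$ the denominator of $\beta^k(z)$ is therefore
\[1+k\xi_3z+O(1/Z)=1+it+O(1/Z),\]
and the numerator has modulus at most $2Z$. Thus on $V$ we have
\[|\beta^k(z)|\leq3Z,\qquad(\beta^k)'(z)=(1+it)^{-2}\big(1+O(1/Z)\big).\]
As $t$ ranges over $[-1,1]$, the number $(1+it)^{-2}$ has modulus in $[\frac12,1]$ and takes every argument modulo $\pi$. Take $Z$ large in terms of $n$, and $A=4Z$.
\end{proof}

\begin{lemma}
For each fixed $\eps>0$ there is $\delta\in(0,\frac12]$ with $\delta^{-1}=g^{O(1)}$ such that, if (1) fails, then some nontrivial element of $\Gamma_j$ is $\eps$-close to the identity.
\end{lemma}

\begin{proof}
If (1) fails, then
\begin{equation}\label{graph}
|p-p'|\leq\delta+2n|\im(p-p')|\qquad\text{for all }p,p'\in K.
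\end{equation}
So the interval $\im K=[t_-,t_+]$ has length at least $\frac1{4n}$. For each $t$ in it choose $p(t)\in K$ with $\im p(t)=t$, and put $e_\pm=p(t_\pm)$.

\emph{Claim: if $\gamma\in\Gamma_j$ and $\|\gamma\|\leq H$, then $\gamma e_-$ and $\gamma e_+$ lie within $CH^4\delta$ of $e_-$ and $e_+$, in some order.}

The maps $\gamma^{\pm1}$ preserve $K\subset\overline\D$, so they are $\Lambda$-Lipschitz on $K$ with $\Lambda=2H^2$. Put $\psi(t)=\im\gamma^{-1}p(t)\in[t_-,t_+]$. By \eqref{graph},
\begin{align}
|\psi(t)-\psi(t')|&\leq\Lambda\big(\delta+2n|t-t'|\big),\label{qi1}\\
|t-t'|&\leq\Lambda\big(\delta+2n|\psi(t)-\psi(t')|\big).\label{qi2}
\end{align}
Let $t_1\leq t_2$ be the imaginary parts of $\gamma e_-$ and $\gamma e_+$, in some order. The points $p(t_1),p(t_2)$ are within $\delta$ of these two points. Hence $\psi(t_1),\psi(t_2)$ are within $\Lambda\delta$ of $t_-,t_+$, in some order. By \eqref{qi1}, the set $\psi([t_1,t_2])$ is then $2\Lambda\delta$-dense in $[t_-,t_+]$. Choose $t\in[t_1,t_2]$ with $|\psi(t)-\psi(t_-)|\leq2\Lambda\delta$. By \eqref{qi2},
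\[t_1-t_-\leq t-t_-\leq5n\Lambda^2\delta.\]
In the same way $t_+-t_2\leq5n\Lambda^2\delta$. The claim now follows from \eqref{graph}.

Let $\eta>0$ be small and $T\geq1$, both to be chosen. Let $H=Ce^T$ be the bound in Lemma \ref{orbit}, and set $\delta=\eta H^{-4}$. For $\gamma$ as in the claim, let $s_\gamma$ be the affine map which takes $e_\pm$ to the nearby points of $\{\gamma e_-,\gamma e_+\}$. Since $|e_+-e_-|\geq\frac1{4n}$, it is $C\eta$-close to the identity. The map $\gamma^*=s_\gamma^{-1}\gamma$ preserves $\{e_-,e_+\}$. The change of coordinate $\zeta=(z-e_-)/(z-e_+)$ has norm at most $C$, and in this coordinate
\[\gamma^*(\zeta)=\lambda\zeta^{\pm1},\qquad\big|\ln|\lambda|\big|\leq CT.\]
Divide the possible values of the sign and of $\ln\lambda\in\C/2\pi i\mathbb Z$ into $CT\eta^{-2}$ boxes of diameter at most $\eta$. Take $T=2\ln(g)+C_\eta$, with $C_\eta$ so large that $\frac{\cosh T-1}{2g-2}$ exceeds the number of boxes.

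By Lemma \ref{orbit}, two distinct elements $\gamma_1,\gamma_2$ fall in the same box. Then $\gamma_1^*(\gamma_2^*)^{-1}$ is the map $\zeta\mapsto(\lambda_1/\lambda_2)\zeta$. Therefore
\[\gamma_1\gamma_2^{-1}=s_{\gamma_1}\,\gamma_1^*(\gamma_2^*)^{-1}\,s_{\gamma_2}^{-1}\]
is $C\eta$-close to the identity. Choose $\eta$ with $C\eta\leq\eps$. Then $\delta^{-1}=\eta^{-1}H^4=g^{O(1)}$.
\end{proof}

\section{A packing inequality}\label{sec-pack}
The sum $\sum d_j^2$ need not be bounded independently of $X$. In this section we show that it becomes bounded once we discard the components hidden in suitable rectangles. All squares and rectangles have sides parallel to the axes, and $tS$ denotes the concentric dilate of a square $S$ by the factor $t$.

\begin{defn}
A \emph{bridge} is a closed rectangle $R$ of width $nh$ and height $h$, together with a set $K_{j(R)}$, $j(R)\in J$, which meets both vertical sides of $R$. Its \emph{end squares} are the two closed squares of side $h$ at the ends of $R$. The bridge \emph{lies in} an open set $U$ if $U$ contains $R$, $K_{j(R)}$, and $3S$ for both end squares $S$.
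\end{defn}

A flat pair $p,p'\in K_j$ gives a bridge with $p,p'$ on its vertical sides. This bridge satisfies
\begin{equation}\label{bridge}
|R|\geq\frac{|p-p'|^2}{2n},\qquad\text{and it lies in }B(z,2d_j)\text{ for every }z\in K_j.
\end{equation}

For a bounded open set $U\subset\C$ define
\[\Psi(U)=\inf_{\sR}\sum\Big\{d_j^2:\ K_j\subset U,\ K_j\not\subset\bigcup\sR\Big\},\]
where $\sR$ runs over finite families of bridges lying in $U$ whose rectangles are pairwise disjoint. Let $\Phi$ be the supremum of $\Psi(B)/|B|$ over all discs $B$. By \eqref{fat} we have $\Psi(U)\leq|U|/\kappa$, so $\Phi$ is finite.

\begin{proposition}\label{pack}
We have $\Phi=g^{O(1)}$.
\end{proposition}

For a countable family of pairwise disjoint open sets $V_i\subset U$, put
\[\Rem(U;\{V_i\})=\sum\big\{d_j^2:\ K_j\subset U,\ K_j\not\subset V_i\text{ for all }i\big\}.\]
Then
\begin{equation}\label{subadd}
\Psi(U)\leq\sum_i\Psi(V_i)+\Rem(U;\{V_i\}).
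\end{equation}
To see this, combine nearly optimal families in $V_1,\dots,V_m$. The components inside the remaining $V_i$ contribute at most $\kappa^{-1}\sum_{i>m}|V_i|$, which tends to $0$.

\begin{lemma}\label{vitali}
Let $U$ be a bounded open set whose boundary consists of at most two circles or rectangles, of total length at most $L$. There is $J'\subset J$ such that the discs $B_i$, $i\in J'$, are pairwise disjoint, lie in $U$, and satisfy
\[\Rem(U;\{B_i\}_{i\in J'})\leq CNL^2.\]
Consequently $\Psi(U)\leq\Phi|U|+CNL^2$.
\end{lemma}

\begin{proof}
Go through the discs $B_j\subset U$ in order of non-increasing radius, and keep each one which is disjoint from those already kept. Suppose that $K_k\subset U$ lies in none of the kept discs. If $B_k\not\subset U$, then $\dist(K_k,\partial U)\leq Ad_k$. Otherwise $B_k$ meets a kept disc $B_i$ with $d_i\geq d_k$. As $B_k$ is not contained in $B_i$, we get $\dist(K_k,\partial B_i)\leq Ad_k$. Corollary \ref{edge}, applied to $\partial U$ and to each $\partial B_i$, bounds the remainder by
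\[CNL^2+CN\sum_{i\in J'}|B_i|\leq CNL^2.\]
The last assertion follows from \eqref{subadd}.
\end{proof}

\begin{lemma}\label{gain}
Let $B$ be a disc.
\begin{enumerate}
\item If a bridge $R$ lies in $B$, then $\Psi(B)\leq\Phi(|B|-|R|)+CN|B|$.
\item If $B'$ is a disc with $\overline{B'}\subset B$, then
\[\Psi(B)\leq\Psi(B')+\Phi(|B|-|B'|)+CN|B|.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), add $R$ to a nearly optimal family in $B\setminus R$, and apply Lemma \ref{vitali} to $B\setminus R$. A component in $B$ which lies neither in $R$ nor in $B\setminus R$ meets $\partial R$. These components contribute at most $CN|B|$, by Corollary \ref{edge} with $L=C\diam B$. Part (2) follows in the same way from \eqref{subadd}, applied to $B'$ and $B\setminus\overline{B'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pack}]
We first show that for every $j\in J$,
\begin{equation}\label{step}
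\Psi(B_j)\leq\big((1-c\delta^2)\Phi+CN\big)|B_j|.
\end{equation}
We consider the two cases of Proposition \ref{dich}.

\emph{Case (1).} By \eqref{bridge}, a bridge of area at least $c\delta^2|B_j|$ lies in $B_j$. So \eqref{step} follows from Lemma \ref{gain}(1).

\emph{Case (2).} Apply Lemma \ref{vitali} to the disc $V$, obtaining discs $B_i$, $i\in J'$. In each $K_i$ choose $p_i,p_i'$ with $|p_i-p_i'|=d_i$. Divide the directions modulo $\pi$ into $20n$ equal intervals. For one of these intervals, the set $J''$ of those $i\in J'$ for which $p_i-p_i'$ has its direction in the interval satisfies
\[\sum_{i\in J''}|B_i|\geq\frac1{20n}\sum_{i\in J'}|B_i|.\]
Let $-\theta$ be the midpoint of that interval, and take $\gamma$ and $s$ from Proposition \ref{dich}. Since $V$ is convex,
\begin{equation}\label{almost}
\big|\gamma p-\gamma p'-se^{i\theta}(p-p')\big|\leq\frac{|s|}{10n}|p-p'|\qquad(p,p'\in\overline V).
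\end{equation}

The map $\gamma$ sends the components inside $V$ bijectively to the components inside $\gamma V$. It sends the $B_i$ to pairwise disjoint round discs. So \eqref{almost} gives
\[\Rem(\gamma V;\{\gamma B_i\}_{i\in J'})\leq CN|\gamma V|.\]
For $i\in J''$, the chord from $\gamma p_i$ to $\gamma p_i'$ makes an angle at most $\frac{\pi}{40n}+\arcsin\frac1{10n}$ with the horizontal. Hence it is a flat pair in $\gamma K_i$. By \eqref{bridge}, \eqref{almost} and $A\geq10$, its bridge lies in $\gamma B_i$ and has area at least $c|\gamma B_i|$.

Now apply \eqref{subadd}, using Lemma \ref{gain}(1) for $i\in J''$ and the definition of $\Phi$ for the other $i$. We obtain
\begin{align*}
\Psi(\gamma V)&\leq\Phi\sum_{i\in J'}|\gamma B_i|-c\,\Phi\sum_{i\in J''}|\gamma B_i|+CN|\gamma V|\\
&\leq\big((1-c)\Phi+CN\big)|\gamma V|.
\end{align*}
Since $|\gamma V|\geq c|B_j|$, Lemma \ref{gain}(2) yields \eqref{step}.

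Finally, let $B$ be any disc. Lemma \ref{vitali}, \eqref{subadd} and \eqref{step} give
\[\Psi(B)\leq\big((1-c\delta^2)\Phi+CN\big)|B|.\]
Thus $\Phi\leq(1-c\delta^2)\Phi+CN$. As $\Phi$ is finite, $\Phi\leq CN\delta^{-2}$.
\end{proof}

Conjugating by a rotation, we get the same result for vertical bridges.

\section{An oscillation inequality}\label{sec-osc}
In this section we prove the local estimate which takes the place of the mean value inequality.

\begin{proposition}\label{osc}
Let $u:W\to\R$ be continuous, and assume the following.
\begin{enumerate}
\item[(a)] If $V$ is open with compact closure in $W$, then $\min_{\partial V}u\leq u\leq\max_{\partial V}u$ on $V$.
\item[(b)] For almost every horizontal or vertical line $L$, the image under $u$ of $(L\cap W)\setminus\bigcup_jK_j$ has measure zero.
\end{enumerate}
Let $a_j\geq|u(K_j)|$ for $j\in J$. Then every closed square $Q$ with $3Q\subset W$ satisfies
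\[|u(Q)|\leq g^{O(1)}\Big(\sum_{K_j\cap3Q\neq\emptyset}a_j^2\Big)^{1/2}.\]
\end{proposition}

\begin{proof}
Let $Q$ be such a square, of side $\ell$. If $K_j$ meets $3Q$, call $j$ \emph{large for $Q$} when $d_j>\ell$ and \emph{small for $Q$} otherwise. Put
\[\Omega(Q)=\bigcup_{j\text{ large}}u(K_j),\qquad m(Q)=|u(Q)\setminus\Omega(Q)|,\qquad e(Q)=\Big(\sum_{j\text{ small}}a_j^2\Big)^{1/2}.\]
By Proposition \ref{count} there are at most $CN$ large indices. By the Cauchy-Schwarz inequality it therefore suffices to show that $m(Q)\leq g^{O(1)}e(Q)$. We only need to consider squares with $e(Q)<\infty$.

\emph{Step 1. Crossing one side.} Let $U$ be the open top third of $3Q$, a rectangle of size $3\ell\times\ell$. Let $\sR$ be a finite family of disjoint bridges lying in $U$. Call $j$ \emph{exposed} if $d_j\leq\ell$, the set $K_j$ meets $\overline U$, and one of the following holds:
\begin{itemize}
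\item $K_j\not\subset\bigcup\sR$;
\item $K_j\subset R$ for some $R\in\sR$, and $\dist(K_j,\partial R)\leq2d_j$.
\end{itemize}
Define $P(\sR)\geq0$ by $P(\sR)^2\ell^2=\sum_{j\text{ exposed}}d_j^2$.

Let $L$ be a horizontal line meeting $U$. Let $\Xi_L$ be the set obtained from $L\cap\overline U$ by replacing each nonempty segment $L\cap R$, $R\in\sR$, with the union of $K_{j(R)}$ and the two end squares of $R$. It is a compact path-connected subset of $\overline U$ which joins the two short sides. We claim that for almost every $L$,
\begin{equation}\label{line}
|u(\Xi_L)\setminus\Omega(Q)|\leq\sum_{\substack{j\text{ exposed}\\ \dist(K_j,L)\leq2d_j}}a_j+\sum_{S\cap L\neq\emptyset}m(S),
\end{equation}
where $S$ runs over the end squares of the bridges in $\sR$.

First consider a point of $L\cap\overline U$ outside the bridges. Either it lies in no $K_j$, and (b) applies, or it lies in some $K_j$ with $j$ exposed or large for $Q$.

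Next let $S$ be an end square of a bridge $R$ which meets $L$, and let $h$ be its side. Then $u(S)$ is covered by $\Omega(S)$ and a set of measure $m(S)$. The index $j(R)$ is large for $S$, so $u(K_{j(R)})\subset\Omega(S)$ as well. Let $j$ be any index which is large for $S$. Then $K_j$ meets $3S\subset U$, and it is within $2h<2d_j$ of both $S$ and $L$. If $d_j>\ell$, then $j$ is large for $Q$. Otherwise $j$ is exposed. Indeed, suppose that $K_j$ lies in a bridge $R'$. If $R'\neq R$, then $S$ is disjoint from $R'$, and if $R'=R$, then every point of $R'$ is within $h$ of $\partial R'$. In both cases $\dist(K_j,\partial R')\leq2d_j$. This proves \eqref{line}.

Average \eqref{line} over the height of $L$. The lines within $2d_j$ of $K_j$ have heights in an interval of length at most $5d_j$, and exposed indices are small for $Q$. By the Cauchy-Schwarz inequality, some $L$ satisfies
\begin{equation}\label{avg}
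|u(\Xi_L)\setminus\Omega(Q)|\leq5P(\sR)\,e(Q)+\frac1\ell\sum_Sh_S\,m(S),
\end{equation}
where $h_S$ is the side of $S$.

\emph{Step 2. Surrounding $Q$.} Do the same in the bottom third of $3Q$, and with vertical bridges in the left and right thirds. Let $\Xi$ be the union of the four resulting sets. Adjacent sets meet in a corner square, so $\Xi$ is connected. A path from the interior of $Q$ to $\partial(3Q)$ crosses one of the four rectangles between its long sides, so it meets $\Xi$. Hence the component of $\C\setminus\Xi$ containing the interior of $Q$ lies in $3Q$. Since $u(\Xi)$ is a compact interval, (a) gives $u(Q)\subset u(\Xi)$. Thus $m(Q)$ is at most the sum of the four bounds \eqref{avg}.

Take the four families of bridges to be empty. Then $P(\emptyset)^2\leq25/\kappa$ by \eqref{fat}. So there is a least finite $\Theta$ such that $m(Q)\leq\Theta e(Q)$ for all the squares under consideration.

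\emph{Step 3. The end squares.} We claim that
\begin{equation}\label{ends}
\sum_Sh_S\,e(S)\leq C_0n^{-1/2}\ell\,e(Q),
\end{equation}
with $C_0$ independent of $n$. Let $\nu$ be the measure with mass $a_j^2$ at $z_j$ for each $j$ small for $Q$. Let $\mathsf M\nu$ be its Hardy-Littlewood maximal function. If $j$ is small for $S$, then $j$ is small for $Q$ and $z_j\in5S$. So for all $x\in S$,
\[e(S)^2\leq\nu(5S)\leq25\pi h_S^2\,\mathsf M\nu(x).\]
The end squares are pairwise disjoint, and their union $E$ has area at most $6\ell^2/n$. Therefore the left side of \eqref{ends} is at most $5\sqrt\pi\int_E(\mathsf M\nu)^{1/2}$. By the weak $(1,1)$ inequality, this integral is at most an absolute constant times $|E|^{1/2}\nu(\C)^{1/2}$. This proves \eqref{ends}.

We now fix $n\geq\max\{10,64C_0^2\}$.

\emph{Step 4. Conclusion.} Choose $\sR$ nearly optimal for $\Psi(U)$. By Lemma \ref{vitali} and Proposition \ref{pack}, the exposed components which lie in $U$ and in no bridge contribute at most $g^{O(1)}\ell^2$ to $\sum d_j^2$. By Corollary \ref{edge}, those which meet $\partial U$ contribute at most $CN\ell^2$, and those inside bridges at most $CN\sum_R|R|\leq CN\ell^2$. So $P(\sR)\leq P$ for some $P=g^{O(1)}$. The same holds on the other three sides.

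Using $m(S)\leq\Theta e(S)$ in \eqref{avg}, and then \eqref{ends}, we get
\[m(Q)\leq4\big(5P+C_0n^{-1/2}\Theta\big)e(Q)\leq\Big(20P+\frac\Theta2\Big)e(Q).\]
By the minimality of $\Theta$, it follows that $\Theta\leq40P$.
\end{proof}

\section{Proof of Theorem \ref{mt}}\label{sec-mt}
Fix an essential simple closed curve $\alpha$ on $\Sigma$. Let $q$ be its Jenkins-Strebel differential on $Y^\circ$ \cite{Str84}. Then
\begin{equation}\label{JS}
\Ext_{Y^\circ}(\alpha)=\ell_q(\alpha)^2/\|q\|,
\end{equation}
where $\ell_q(\alpha)$ is the least length of a curve homotopic to $\alpha$ in the flat metric $|q|^{1/2}$. Lift this metric to $W^\circ$, write $\diam_q$ for diameter in it, and set $a_j=\diam_q(D_j)$.

\begin{lemma}\label{local}
If $Q$ is a closed square with $3Q\subset W$, then
\[\diam_qf(Q)\leq g^{O(1)}\Big(\sum_{K_j\cap3Q\neq\emptyset}a_j^2\Big)^{1/2}.\]
\end{lemma}

\begin{proof}
The flat metric makes $W^\circ$ a proper CAT(0) space in which every geodesic segment extends to a line. Given $x,x'\in f(Q)$, extend the segment between them to a ray, and let $b$ be its Busemann function. Then $b$ is convex and $1$-Lipschitz, and $|b(x)-b(x')|$ is the distance from $x$ to $x'$. It suffices to apply Proposition \ref{osc} to $u=b\circ f$. Clearly $|u(K_j)|\leq a_j$.

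From every point there is a ray along which $b$ decreases at unit speed. Extend it backwards to a line. By convexity, $b$ is strictly monotone on this line, and the line leaves every compact set in both directions. This gives (a).

The quasiconformal map $f$ is absolutely continuous on almost every horizontal or vertical line, and $b$ is locally Lipschitz in the Euclidean metric. Almost every such line meets the limit set in a null set. This gives (b).
\end{proof}

Give $W$ its hyperbolic metric, with discs $B_W(z,t)$ and area element $dA$. Define
\[r(z)=\tfrac12\min\{1,\inj_Y(z)\},\qquad\N_j=\{z\in W:\ B_W(z,r(z))\cap K_j\neq\emptyset\}.\]
The function $r$ is $\frac12$-Lipschitz. Hence
\begin{equation}\label{slow}
\tfrac12r(z)\leq r(w)\leq\tfrac32r(z)\qquad\text{for }w\in B_W(z,r(z)).
\end{equation}
By Koebe's distortion theorem, Euclidean distances on $B_W(z,3)$ are comparable, with absolute constants, to hyperbolic distances multiplied by $\dist(z,\partial W)$. Let $h_j$ be the hyperbolic diameter of $K_j$. The next lemma is our overlap inequality.

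\begin{lemma}\label{overlap}
For every $j\in J$ the following hold.
\begin{enumerate}
\item $\min\{1,h_j\}\leq CN\,r(z)$ for all $z\in K_j$.
\item $\int_{\N_j}r^{-2}\,dA\leq g^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<t\leq1$. If $K_i$ meets $B_W(z,t)$ and $h_i\geq t$, then $K_i$ contains two points of $B_W(z,2t)$ at hyperbolic distance at least $t/2$. By Koebe's theorem and Proposition \ref{count},
\begin{equation}\label{hcount}
\#\{i\in J:\ h_i\geq t,\ K_i\cap B_W(z,t)\neq\emptyset\}\leq CN.
\end{equation}

For (1), let $t=\min\{1,h_j\}$, and let $\beta\in\Gamma_0$ move $z$ by $2\inj_Y(z)$. The sets $\beta^kK_j$ with $0\leq k<t/(2\inj_Y(z))$ are distinct, and they all meet $B_W(z,t)$. So $t\leq CN\inj_Y(z)$ by \eqref{hcount}, and (1) follows.

For (2), put $r_0=\min_{K_j}r$. By \eqref{slow} we have $r\geq\frac23r_0$ on $\N_j$.

\emph{Case $h_j\leq1$.} By (1), $h_j\leq CNr_0$, and so $r\leq CNr_0$ on $K_j$. Thus $\N_j$ lies in a hyperbolic disc of radius $\min\{2,CNr_0\}$. The integral is at most $CN^2$.

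\emph{Case $h_j>1$.} By (1), $r_0\geq c/N$. By \eqref{hcount} with $t=1$, each point of $W$ lies in at most $CN$ of the sets $\gamma\N_j$, $\gamma\in\Gamma_0$. So the area of $\N_j$ is at most $CN$ times the area of $Y$. The integral is at most $CN^3g$.
\end{proof}

\begin{lemma}\label{energy}
We have $\sum_{j\in\Gamma_0\backslash J}a_j^2\leq g^{O(1)}\|q\|$.
\end{lemma}

\begin{proof}
In this proof $r$, $dA$ and all distances refer to the hyperbolic metric of $W^\circ$. Each $D_j$ is a hyperbolic disc which embeds in $Y^\circ$, so its radius $\rho_j$ is at most $\ln(4g-2)$. Together with Lemma \ref{overlap}(1) for $X=X_M$, this gives
\begin{equation}\label{radius}
\rho_j\leq g^{O(1)}r(w)\qquad(w\in D_j).
\end{equation}

Write $|q|=F\,dA$, and choose equivariantly a point $w_j\in D_j$ where $F$ is largest. The mean value inequality for holomorphic functions gives
\[a_j^2\leq4\rho_j^2F(w_j)\leq\frac{C\rho_j^2}{r(w_j)^2}\int_{B_{W^\circ}(w_j,r(w_j))}F\,dA.\]
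We sum over $\Gamma_0\backslash J$ and unfold. It is then enough to bound, for each $z\in W^\circ$, the sum of $\rho_j^2/r(w_j)^2$ over those $j\in J$ with $z\in B_{W^\circ}(w_j,r(w_j))$.

For these $j$ we have $\frac23r(z)\leq r(w_j)\leq2r(z)$ by \eqref{slow}. The disc $D_j$ contains a closed disc of radius $\rho_j'=\min\{\rho_j,r(z)\}$ which contains $w_j$. These smaller discs are pairwise disjoint and lie within $4r(z)$ of $z$. Hence $\sum(\rho_j')^2\leq Cr(z)^2$. Finally $\rho_j\leq g^{O(1)}\rho_j'$ by \eqref{radius}, so the sum is at most $g^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt}]
Define a $\Gamma_0$-invariant Borel function on $W$ by
\[\varrho(z)=\frac1{r(z)}\Big(\sum_{j:\,z\in\N_j}a_j^2\Big)^{1/2}.\]
By Lemmas \ref{overlap} and \ref{energy},
\begin{equation}\label{area}
\int_Y\varrho^2\,dA=\sum_{j\in\Gamma_0\backslash J}a_j^2\int_{\N_j}r^{-2}\,dA\leq g^{O(1)}\|q\|.
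\end{equation}

By Koebe's theorem there is an absolute $c_0\in(0,1)$ such that for each $z\in W$ some square $Q$ satisfies $B_W(z,c_0r(z))\subset Q$ and $3Q\subset B_W(z,r(z))$. So Lemma \ref{local} gives
\begin{equation}\label{ball}
\diam_qf\big(B_W(z,c_0r(z))\big)\leq g^{O(1)}r(z)\varrho(z).
\end{equation}

Let $\omega$ be a rectifiable loop in $Y$ homotopic to $\alpha$, with hyperbolic arc length $ds$. Since $r$ is $\frac12$-Lipschitz, an arc with $\int ds/r\leq c_0/2$ has length less than $c_0r(z)$ on either side of each of its points $z$. An essential loop through $z$ has length at least $4r(z)$, so $\int_\omega ds/r>c_0/2$. We may therefore cut one period of a lift of $\omega$ into arcs $\omega_k$ with
\[\frac{c_0}4\leq\int_{\omega_k}\frac{ds}r\leq\frac{c_0}2.\]
Each $\omega_k$ lies in $B_W(z,c_0r(z))$ for every $z\in\omega_k$. By \eqref{ball},
\[\diam_qf(\omega_k)\leq g^{O(1)}\inf_{\omega_k}(r\varrho)\leq g^{O(1)}\int_{\omega_k}\varrho\,ds.\]
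The images under $f$ of the two endpoints of the lift differ by a deck transformation representing $\alpha$. So their distance is at least $\ell_q(\alpha)$. Summing over $k$, we obtain
\begin{equation}\label{length}
\ell_q(\alpha)\leq g^{O(1)}\int_\omega\varrho\,ds.
\end{equation}

It remains to apply the Cauchy-Schwarz inequality along the loops $\omega$, which is built into the definition of extremal length. Testing that definition with the metric $\varrho\,ds$, and using \eqref{area}, \eqref{length} and \eqref{JS}, we find
\[\Ext_Y(\alpha)\geq\frac{\big(\inf_\omega\int_\omega\varrho\,ds\big)^2}{\int_Y\varrho^2\,dA}\geq g^{-C}\,\frac{\ell_q(\alpha)^2}{\|q\|}=g^{-C}\Ext_{Y^\circ}(\alpha).\]
As $\alpha$ is arbitrary, \eqref{kerck} gives $d_T(Y,Y^\circ)\leq\frac C2\ln(g)$. This holds for every component $\Sigma$ of $\partial_0M$, which proves the theorem.
\end{proof}

\section{Proofs of Theorems \ref{mt-2} and \ref{mt-3}}\label{sec-last}
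The diameter and the derivative are related by a Schwarz lemma.

\begin{lemma}\label{schwarz}
For every $X$ we have $\|d\sigma_M(X)\|\leq\tanh(\diam(\sigma_M))$.
\end{lemma}

\begin{proof}
Represent a unit tangent vector at $X$ by a Beltrami differential $\mu$ with $\|\mu\|_\infty=1$. For $t\in\D$ let $Y_t$ be one component of $\sigma_M([t\mu])$, and let $v$ be the derivative of $Y_t$ at $t=0$. We may assume that $v\neq0$. By Theorem \ref{green}, the function
\[t\mapsto\ln\tanh d_T(Y_0,Y_t)-\ln|t|\]
is subharmonic on $\D\setminus\{0\}$. It tends to $\ln\|v\|$ as $t\to0$, so it extends subharmonically to $\D$. Its upper limit as $|t|\to1$ is at most $\ln\tanh(\diam(\sigma_M))$. The maximum principle gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-2}]
By Theorem \ref{mt}, $\diam(\sigma_M)\leq2C\ln(g)$. Now apply Lemma \ref{schwarz} and the inequality $\tanh x\leq1-e^{-2x}$ for $x\geq0$.
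\end{proof}

For the lower bound we estimate $d\sigma_M$ by a Poincar\'e series, as McMullen does in \cite{McM90}. One may compare the examples in \cite{Ken10}.

\begin{lemma}\label{ortho}
Suppose that the structure with geodesic boundary contains a geodesic arc of length $\ell>0$ perpendicular to the boundary at both ends. Then $\|d\sigma_M(X_M)\|\geq1-8\ell$.
\end{lemma}

\begin{proof}
A lift of the arc is the common perpendicular of two boundary planes. Normalize so that the corresponding discs are $D_0=\{|z|\geq1\}$ and $D_1=\{|z|\leq e^{-\ell}\}$. Then $W^\circ=\D$.

The reflection in $\partial D_1$ commutes with $\Gamma_1^\circ$, and it maps the interior of $D_0$ to $V=\{|z|<e^{-2\ell}\}$. The $\Gamma_1^\circ$-translates of $D_0$ are pairwise disjoint, so the same is true for $V$. Since $V\subset D_1$, all the $\Gamma^\circ$-translates of $V$ are pairwise disjoint.

Define a $\Gamma^\circ$-invariant Beltrami differential $\mu$ by setting $\mu=d\bar z/dz$ on $V$ and $\mu=0$ off the orbit of $V$. It gives a tangent vector at $X_M$ of norm at most $1$. The $Y^\circ$-component of its image under $d\sigma_M$ is represented by $\mu|_{\D}$. The Poincar\'e series $q=\frac1\pi\sum_{\gamma\in\Gamma_0^\circ}\gamma^*(dz^2)$ has $\|q\|\leq1$, and
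\[\Big|\int_{Y^\circ}\mu q\Big|=\frac1\pi\Big|\int_\D\mu\,dx\,dy\Big|\geq\frac{|V|-|\D\setminus V|}{\pi}=2e^{-4\ell}-1\geq1-8\ell.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-3}]
For each $g\geq2$, Frigerio, Martelli and Petronio \cite{FMP03} construct compact orientable hyperbolic manifolds with connected geodesic boundary of genus $g$. They are glued from $g$ regular truncated tetrahedra with dihedral angle $\theta=\frac\pi{3g}$. Let $M$ be one of them.

The truncation triangles are equilateral with angles $\theta$, so their side $b$ satisfies $\cosh b=\cos\theta/(1-\cos\theta)$. The other faces are right-angled hexagons. Hence an internal edge, which is perpendicular to the boundary at both ends, has length $\ell$ with
\[\cosh\ell=\frac{\cosh b}{\cosh b-1}=\frac{\cos\theta}{2\cos\theta-1}.\]
Since $\theta\leq\pi/6$, we get
\[\frac{\ell^2}2\leq\cosh\ell-1\leq\frac{\theta^2}{2(\sqrt3-1)},\]
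and so $\ell\leq\frac5{4g}$. Lemma \ref{ortho} gives $\|d\sigma_M(X_M)\|\geq1-10/g$.

For $g>e^4$, Lemma \ref{schwarz} now yields
\[\diam(\sigma_M)\geq\frac12\ln\Big(\frac g5-1\Big)\geq\frac12\ln(g)-2.\]
For smaller $g$ the asserted lower bound is negative, so it holds trivially. Together with Theorems \ref{mt} and \ref{mt-2}, these bounds give the stated growth of $\mathcal D(g)$ and $\mathcal C(g)$.
\end{proof}

\end{document}
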